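\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\An}{\mathcal{A}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Non-periodic tangencies on the boundary of Anosov representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

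\begin{document}
\maketitle

\begin{abstract}
We show that, for every odd $d\ge7$, the boundary of the set of projective
Anosov representations in a full representation variety
$\Hom(\Gamma,\SL(d,\R))$ can have an open piece without cusps. Every
representation in this piece is a quasi-isometric embedding with a uniform
eigenvalue gap. For generic and for almost every such representation, the
fixed lines and hyperplanes of all elements are transverse as well. The Anosov
property is lost through a tangency between two limit curves, at points
fixed by no element of the group. We also find a cusp-free piece in the
boundary of a component of Anosov representations of $F_2$ in $\SL(3,\R)$.
\end{abstract}

\section{Introduction}

A basic open problem about discrete subgroups of Lie groups is to describe how
Anosov representations degenerate. These representations, introduced by
Labourie \cite{La} and Guichard, Wienhard \cite{GW}, generalize convex
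cocompact Kleinian groups. For a torsion-free hyperbolic group $\Gamma$, the
(projective) Anosov representations form an open set
$\An\subset\Hom(\Gamma,\SL(d,\R))$. Individual elements of $\Gamma$, which
correspond to periodic orbits of its geodesic flow, can certify that $\rho$ has
left $\An$ in two ways:
\begin{description}
\item[(C)] \emph{a cusp}: for some $\gamma\ne1$ the matrix $\rho(\gamma)$ is not
proximal, that is, its two largest eigenvalues have the same modulus;
\item[(T)] \emph{a periodic tangency}: there are $\gamma,\delta\neq1$, with
$\gamma^+\ne\delta^-$ in $\partial\Gamma$, such that the attracting line of
$\rho(\gamma)$ lies in the repelling hyperplane of $\rho(\delta)$.
\end{description}
Our use of the word cusp is generous. It includes accidental parabolics, and
every representation that is Anosov relative to non-trivial peripheral
subgroups.

Bers \cite{Be} conjectured, and McMullen \cite{Mc} proved, that cusps are dense
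in the boundary of a Bers slice. The same holds for Schottky space and for more
general deformation spaces of Kleinian groups \cite{CCHS,CH}. Boundary groups
without cusps do exist there, but they are distorted, and they are limits of
cusps. The question we settle is whether cusps remain dense in $\partial\An$ in
higher rank.

Points of $\partial\An$ in higher rank have been studied mostly inside special
families. Gu\'eritaud, Guichard, Kassel, Wienhard \cite{GGKW} give examples in a
product of rank one groups. Lee, Lee, Stecker \cite{LLS} determine the boundary
for triangle reflection groups in $\SL(3,\R)$. Tsouvalas \cite{Ts} exhibits an
undistorted limit of Anosov representations of $F_2$, which is of type (C); see
also \cite{CLP} for undistorted free groups that are not such limits.
Recently Bobb, Farre \cite{BF} described the coaffine boundary points, where the
eigenvalue gap tends to zero along curves converging to a lamination. None of
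these works controls a whole neighborhood of a boundary point in $\partial\An$
on which (C) fails. We construct such a neighborhood.

Throughout, $\lambda_1\ge\dots\ge\lambda_d$ are the moduli of the eigenvalues of
a matrix, and $\sigma_1\ge\dots\ge\sigma_d$ are its singular values.

\begin{maintheorem}\label{t.A}
Let $d\ge7$ be odd. There are a free product $\Gamma=H_1*H_2$ of two closed
surface groups and a smooth open set $\UU\subset\Hom(\Gamma,\SL(d,\R))$ such that
$\BB=\partial\An\cap\UU$ is non-empty, each of its points is also a limit of
points of $\UU\setminus\overline{\An}$, and for every $\rho\in\BB$
\begin{itemize}
\item[(a)] $\inf_{\gamma\ne1}\lambda_1(\rho(\gamma))/\lambda_2(\rho(\gamma))>1$;
in particular, cusps are not dense in $\partial\An$;
\item[(b)] $\rho$ is a quasi-isometric embedding;
\item[(c)] $\rho|H_1$ and $\rho|H_2$ are Anosov, and the limit hyperplane at some
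$y\in\partial H_2$ is tangent to the limit curve of $H_1$ at some
$x\in\partial H_1$.
\end{itemize}
Moreover, let $m=\dim\UU$. There is a $\sigma$-compact set $\NN\subset\BB$, meagre
in $\BB$ and of zero $(m-1)$-dimensional Hausdorff measure, such that for
$\rho\in\BB\setminus\NN$
\begin{itemize}
\item[(d)] the pair $(x,y)$ is unique, and neither $x$ nor $y$ is fixed by a
non-trivial element of $\Gamma$;
\item[(e)] $\rho$ has no periodic tangency.
\end{itemize}
\end{maintheorem}

Since $\BB$ locally separates $\UU$, its non-empty open subsets have positive
$(m-1)$-dimensional measure. So (d) and (e) are typical in both senses.
Newhouse, Palis \cite{NP} conjectured that generic arcs leaving the Morse--Smale
diffeomorphisms first bifurcate at periodic orbits. For arcs of representations
crossing $\BB$ the opposite happens.

\begin{cor}\label{c.arcs}
For $1\le r\le\infty$ there is a non-empty open set of $C^r$ arcs in $\UU$,
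starting in $\An$ and leaving it, in which a generic arc has the following
property: its first non-Anosov representation is a quasi-isometric embedding of
neither type \emph{(C)} nor type \emph{(T)}.
\end{cor}

The method also applies to the free group of rank two in the lowest possible
dimension. Here the tangency is periodic, and the statement concerns one
component of $\An$.

\begin{maintheorem}\label{t.B}
There is a connected component of $\An\subset\Hom(F_2,\SL(3,\R))$ whose boundary
has a non-empty relatively open subset consisting of quasi-isometric embeddings
for which every non-trivial element has three eigenvalues of distinct moduli.
\end{maintheorem}

The mechanism in Theorem~\ref{t.B} is a version for groups of the heteroclinic
connections that Avila, Bochi, Yoccoz \cite{ABY} found on the boundary of
uniformly hyperbolic $\SL(2,\R)$-cocycles. We do not decide the density of cusps
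when $\Gamma$ itself is a closed surface group.

The proofs rest on ping-pong. Combination theorems such as \cite{DKL} require the
limit sets of the two factors to be transverse, and we must work up to the
moment when they touch. The difficulty is recurrence: a word may pass by the
tangency many times, arbitrarily closely, and could lose its eigenvalue gap
before the tangency forms. Two ingredients prevent this. The factors are glued
by an almost singular matrix, so that each passage is followed by a strong
contraction. And a Harnack-type inequality shows that, as long as the limit sets
do not cross, a passage cannot undo that contraction.

\section{Overview of Anosov representations}\label{s.over}

We identify $\R^d$ with its dual by an inner product, and write
$\kappa(g)=\sigma_2(g)/\sigma_1(g)$. If $\sigma_p(g)>\sigma_{p+1}(g)$, then
$U_p(g)$ is the span of the $p$ longest axes of the image of the unit ball. Note
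that $U_p(g^T)=U_{d-p}(g^{-1})^\perp$.

By \cite{KLP,BPS}, a representation $\rho$ of a torsion-free hyperbolic group $H$
is \emph{$p$-Anosov} if and only if there are $C,a>0$ with
\begin{equation}\label{e.dom}
\sigma_{p+1}(\rho(h))/\sigma_p(\rho(h))\le Ce^{-a|h|}\qquad\text{for all }h\in H.
\end{equation}
\emph{Anosov} means $1$-Anosov. A representation is a quasi-isometric embedding
if $\log\sigma_1(\rho(h))\ge a|h|-C$ for some $C,a>0$. We use the following
standard facts.

\paragraph{Limit maps \cite{GW,BPS}.}
An Anosov representation has continuous maps
$\xi,\xi^*\colon\partial H\to\mathbb P(\R^d)$ such that the lines $\xi(x)$ and the
hyperplanes $\xi^*(x)^\perp$ are equivariant, and $\xi(x)\subset\xi^*(y)^\perp$
only for $x=y$. For $h\ne1$ the matrix $\rho(h)$ is proximal, with attracting line
$\xi(h^+)$ and repelling hyperplane $\xi^*(h^-)^\perp$. The ratio
$\lambda_1/\lambda_2$ is bounded away from $1$, by \eqref{e.dom} and because stable
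lengths are bounded away from $0$. If $h_j\to x$ and $h_j^{-1}\to x'$, then every
accumulation point of $\rho(h_j)/\|\rho(h_j)\|$ is a non-zero multiple of
$\xi(x)\xi^*(x')^T$. Here and below we use the same symbol for a line and for a
vector spanning it.

\paragraph{Stability \cite{BPS,BCLS}.}
Near a $p$-Anosov representation $\rho_0$, inequality \eqref{e.dom} holds with
uniform constants. Along a geodesic $1=h_0,h_1,\dots$ in $H$, the distance from
$U_p(\rho(h_j))$ to $U_p(\rho(h_{j+1}))$ is then $O(e^{-aj})$, uniformly. Hence, if
$\sigma_p(\rho_0(h))>\sigma_{p+1}(\rho_0(h))$ for all $h\ne1$, both $U_p(\rho(h))$
and the ratio in \eqref{e.dom} converge as $\rho\to\rho_0$, \emph{uniformly in}
$h\ne1$. In an analytic family, $\xi$ depends analytically on $\rho$ as a H\"older
map \cite[Theorem 6.1]{BCLS}. In particular the dependence is locally Lipschitz
for the uniform norm.

\paragraph{Hitchin representations \cite{La,Go}.}
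Let $H\subset\PSL(2,\R)$ be a closed surface group and
$\iota\colon\PSL(2,\R)\to\SL(d,\R)$ the irreducible representation, $d$ odd. Then
$\iota|H$ is $p$-Anosov for all $p$, and $\Hom(H,\SL(d,\R))$ is an analytic manifold
near it. For all nearby representations, $\xi(\partial H)$ is a $C^1$ embedded
circle.

\section{The families}\label{s.fam}

Let $H_1,H_2$ be non-trivial torsion-free hyperbolic groups, with Anosov
representations $\rho_1,\rho_2$ in $\SL(d,\R)$ and limit maps $\xi_i,\xi_i^*$.
Unless otherwise stated, $h$ and $k$ denote non-trivial elements of $H_1$ and
$H_2$, respectively. Given an invertible matrix $B$, define a representation
$\rho=\Phi(\rho_1,\rho_2,B)$ of $\Gamma=H_1*H_2$ by
\[
\rho(h)=\rho_1(h),\qquad \rho(k)=B^{-1}\rho_2(k^{-1})^TB.
\]
Its restriction to $H_2$ is Anosov, with limit line $B^{-1}\xi_2^*(y)$ and limit
hyperplane $(B^T\xi_2(y))^\perp$ at $y$. Put
\[
F(y,x)=\xi_2(y)^TB\,\xi_1(x),\qquad M(k,h)=\rho_2(k)^TB\rho_1(h).
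\]
Thus $F(y,x)=0$ means that the limit line at $x\in\partial H_1$ lies in the limit
hyperplane at $y\in\partial H_2$. Also $\rho(kh)=B^{-1}M(k^{-1},h)$.

Fix a unit vector $v$ and $0<c\le1$. We consider three hypotheses.
\begin{itemize}
\item[$(P_1)$] $B^{-1}=s(vv^T+R)$ for some $s\ne0$ and some $R$ with
$\|R\|\le c^2/64$.
\item[$(P_2)$] $|v^TM(k,h)v|\ge c\,\|M(k,h)\|$ for all $h,k$.
\item[$(P_3)$] There are $C,a>0$ with $\|M(k,h)\|\ge C^{-1}e^{a(|h|+|k|)}$ for all
$h,k$.
\end{itemize}
If $B_0$ is symmetric with kernel $\R v$, its adjugate is a non-zero multiple of
$vv^T$. So \emph{$(P_1)$ holds for every invertible $B$ close enough to $B_0$.}

\begin{prop}\label{p.pp}
If $F$ has a zero, then $\rho$ is not Anosov. If $(P_1)$--$(P_3)$ hold, then
\begin{enumerate}
\item $\inf_{\gamma\ne1}\lambda_1(\rho(\gamma))/\lambda_2(\rho(\gamma))>1$;
\item $\rho$ is a quasi-isometric embedding;
\item if $F$ has no zero, then $\rho$ is Anosov;
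\item if $F(k^+,h^+)\ne0$ for all $h,k$, then $\rho$ has no periodic tangency.
\end{enumerate}
\end{prop}

\begin{proof}
The sets $\partial H_1,\partial H_2$ are disjoint in $\partial\Gamma$, and the limit
maps of an Anosov $\rho$ would restrict to those of the factors. This gives the
first assertion. Assume now $(P_1)$--$(P_3)$, and consider the cone
\[
\CC=\{u\ne0:\ |u-\ip uv v|\le\tfrac c2|\ip uv|\}.
\]
If $|w|\le2$ and $|\ip wv|\ge c/2$, then $|Rw|\le c^2/32$, and so
\begin{equation}\label{e.cone}
w'=(vv^T+R)w\quad\text{satisfies}\quad w'\in\CC,\quad|\ip{w'}v|\ge c/4 .
\end{equation}
Write $\rho(kh)=s\|M\|\,T$, where $M=M(k^{-1},h)$ and $T=(vv^T+R)M/\|M\|$. If
$u\in\CC$ and $\ip uv=1$, then \eqref{e.cone} applies to $w=Mu/\|M\|$, by $(P_2)$.
Therefore $T\CC\subset\CC$, and $T$ multiplies $|\ip uv|$ by at least $c/4$ on
$\CC$. Since $\sigma_1(vv^T+R)\le2$ and $\sigma_2(vv^T+R)\le\|R\|$, we also have
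\[
\|{\textstyle\bigwedge^2}T\|\le2\|R\|\,\kappa(M)\le(c/4)^2\,\kappa(M)/2 .
\]

Call $\gamma=k_1h_1\cdots k_\ell h_\ell$ a \emph{standard word}. For $\ell\ge1$, let
$M_i,T_i$ be the matrices attached to its pairs and $P=T_1\cdots T_\ell$. Vectors
of $\CC$ grow under the iterates of $P$ at exponential rate at least
$(c/4)^\ell$. Hence $\sigma_1(P)\ge\lambda_1(P)\ge(c/4)^\ell$. Both
$\sigma_1\sigma_2(P)$ and $\lambda_1\lambda_2(P)$ are at most
$(c/4)^{2\ell}\prod_i(\kappa(M_i)/2)$. It follows that
\begin{equation}\label{e.gap}
\max\Big\{\kappa(\rho(\gamma)),\
\frac{\lambda_2(\rho(\gamma))}{\lambda_1(\rho(\gamma))}\Big\}
\le\prod_{i=1}^\ell\frac{\kappa(M_i)}2\le2^{-\ell}.
\end{equation}
It also follows that $\lambda_2(P)<(c/4)^\ell$. So the repelling hyperplane of
$\rho(\gamma)$ misses $\CC$, and then its attracting line lies in $\CC\cup\{0\}$.

Every element of $\Gamma$ is conjugate to a standard word or into a factor. This
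proves (1).

Every element becomes standard after multiplication by at most one generator on
each side, so it is enough to verify (2) and (3) on standard words. By
\eqref{e.gap} and $\det\rho(\gamma)=1$, we have
$\sigma_1(\rho(\gamma))\ge2^{\ell/2}$. By $(P_3)$,
\[
\log\sigma_1(\rho(\gamma))\ge\sum_i\log\big(|s|\,\|M_i\|\,c/4\big)
\ge a|\gamma|-C'\ell .
\]
A convex combination of these two bounds on $\log\sigma_1$ gives (2).

The closure of the set of normalized matrices $\rho_i(g)/\|\rho_i(g)\|$,
$g\in H_i$, is compact. It consists of invertible matrices and of rank one
matrices whose image is a value of $\xi_i$. If $F$ has no zero, then
$X_2^TBX_1\ne0$ for all $X_1,X_2$ in these two closures. Hence $\|M(k,h)\|$ is at
least a constant times $\|\rho_2(k)\|\|\rho_1(h)\|$. As $\sigma_1\sigma_2$ is
submultiplicative,
\[
\kappa(M(k,h))\le\min\{1,\ C''\kappa(\rho_2(k))\kappa(\rho_1(h))\}.
\]
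So $\kappa(M(k,h))/2\le e^{-a'(|h|+|k|)}$ for some $a'>0$, and \eqref{e.gap}
gives (3).

We turn to (4). For a fixed point $z=\gamma^+$, let $L(z)$ be the attracting line
of $\rho(\gamma)$ and $\Pi(z)$ the repelling hyperplane of $\rho(\gamma^{-1})$.
These depend only on $z$, equivariantly. We must show that
$L(z)\not\subset\Pi(z')$ for distinct fixed points $z,z'$.

A point of $\partial\Gamma$ is either an infinite reduced word, or a finite reduced
word followed by a point of some $\partial H_i$, which we regard as a last,
infinite, syllable. It has \emph{type} $i$ if its first syllable belongs to
$H_i\cup\partial H_i$. An infinite word that is a fixed point is eventually
periodic. We claim that, for fixed points $z$,
\begin{equation}\label{e.types}
L(z)\subset\CC\cup\{0\}\ \text{ in type }2,\qquad
\Pi(z)\cap\CC=\emptyset\ \text{ in type }1 .
\end{equation}
Indeed, let one of $h,k$ tend to infinity in $(P_2)$, keeping the other fixed. The
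normalized matrices accumulate on rank one matrices, and we obtain
$|\ip wv|\ge c|w|$ for all vectors $w$ of the forms
\[
\xi_2^*(y),\qquad\rho_2(k)^TB\xi_1(x),\qquad
\xi_1^*(x),\qquad\rho_1(h)^TB^T\xi_2(y).
\]
For such $w$ we have $B^{-1}w\in\CC$, by \eqref{e.cone}, and
$w^\perp\cap\CC=\emptyset$. This proves \eqref{e.types} for $z=y$, $k^{-1}x$, $x$ and
$h^{-1}y$, respectively. We already know it for $z=\delta^{\pm}$ with $\delta$
standard. Any other fixed point of type $2$ is the image of some $y$, $k^{-1}x$ or
$\delta^+$ under a standard word. Any other fixed point of type $1$ is the image of
some $x$, $h^{-1}y$ or $\delta^-$ under the inverse of a standard word. Standard
words send $\CC$ into itself, so \eqref{e.types} follows.

Now take $z\ne z'$. After applying an element of $\Gamma$, either both lie in the
same $\partial H_i$, where transversality is known, or they have different types.
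If $z$ has type $2$, we conclude by \eqref{e.types}. If $z$ has type $1$ and one of
the two first syllables is finite, applying the inverse of that syllable
exchanges the types. The only remaining case is $z\in\partial H_1$,
$z'\in\partial H_2$, which is the hypothesis of (4).
\end{proof}

\section{Proof of Theorem~\ref{t.B}}

Take $H_1=H_2=\mathbb Z$. Let $\rho_2(1)$ and $\rho_1(1)$ be diagonal, with
positive entries $\alpha_i$ and $\beta_j$, respectively, such that
$\alpha_i>10^3\alpha_{i+1}$ and $\beta_j>10^3\beta_{j+1}$. Put
\[
B_0=\begin{pmatrix}0&1&-1\\1&0&-1\\-1&-1&2\end{pmatrix},\qquad
v=\frac{(1,1,1)}{\sqrt3},\qquad c=\frac14 .
\]
The kernel of $B_0$ is $\R v$. Let $B$ be invertible, close enough to $B_0$ for
$(P_1)$, and with entries within $1/2$ of those of $B_0$. Suppose that
$B_{11}\ge0$.

The entries of $M=M(p,q)$ are $M_{ij}=\alpha_i^pB_{ij}\beta_j^q$. If $p,q>0$, then
$M_{11},M_{12},M_{21}$ are non-negative, and we let $S$ be their sum. For the other
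signs of $p,q$, let $S$ be the largest of $|M_{13}|,|M_{31}|,|M_{33}|$. In all
cases each entry not involved in $S$ has modulus at most $0.006\,S$. Therefore
\[
|v^TMv|=\tfrac13\Big|\sum M_{ij}\Big|\ge0.3\,S,\qquad\|M\|\le1.05\,S,
\]
which gives $(P_2)$. For $p,q>0$ we have
$\|M\|^2\ge M_{12}M_{21}\ge\frac14\alpha_3^{-p}\beta_3^{-q}$, and in the other cases
$S\ge\frac12\,10^{3(|p|+|q|)}$. This gives $(P_3)$. By Proposition~\ref{p.pp}, $\rho$
is Anosov if $B_{11}>0$. If $B_{11}=0$, it is a non-Anosov quasi-isometric embedding
for which $\rho(\gamma)$ and $\rho(\gamma^{-1})$ are proximal for all $\gamma\ne1$.

Changing the last entry of $B_0$ slightly, we get an invertible $B$ with
$B_{11}=0$. Let the parameters $(\rho_1,\rho_2,B)$ vary in a small ball around such a
point, and conjugate the resulting representations by $\SL(3,\R)$. We obtain an
open set $\UU\subset\Hom(F_2,\SL(3,\R))$, because matrices with simple real spectrum
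can be diagonalized continuously. The part $B_{11}>0$ of $\UU$ is connected, so it
lies in one component $\An_0$ of $\An$.

Finally, $B_{11}B_{33}/(B_{13}B_{31})$ is the cross-ratio of the two limit lines of
$H_1$ and the two limit hyperplanes of $H_2$. This cross-ratio is continuous and
non-zero on all of $\An$, so it is positive on $\An_0$. Hence
$\An_0\cap\UU=\{B_{11}>0\}$ and $\partial\An_0\cap\UU=\{B_{11}=0\}$. This proves
Theorem~\ref{t.B}. \qed

\section{Arguments in the Hitchin setting}

From now on $d=2n+1$, with $n\ge3$.

\subsection{The gluing matrix}

Evaluating at $(\cos\frac x2,\sin\frac x2)$ identifies binary forms of degree $2n$
with trigonometric polynomials of degree at most $n$ on
$\partial\mathbb H^2=\R/2\pi\mathbb Z$. We realize $\iota$ on the dual space. Choose
an inner product for which $\iota$ sends rotations to orthogonal matrices and
diagonal matrices to symmetric ones, and identify both spaces with $\R^d$. Thus a
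vector $f$ is also a polynomial, $f(x)=\ip f{e(x)}$, where $e(x)$ is evaluation at
$x$. The vector $\iota(g)e(x)$ is a positive multiple of $e(gx)$. We write $\one$
for the constant polynomial.

Let $E_p(x)$ be the span of $e(x),e'(x),\dots,e^{(p-1)}(x)$, so that $E_p(x)^\perp$
consists of the polynomials vanishing to order at least $p$ at $x$. Suppose that
$g$ moves the center $o$ of the rotations by a distance $t>0$. By the Cartan
decomposition, $\sigma_{p+1}(\iota(g))/\sigma_p(\iota(g))=e^{-t}$, and there are
points $x_g,y_g$ such that for all $p$
\begin{equation}\label{e.cartan}
U_p(\iota(g))=E_p(x_g),\qquad U_p(\iota(g)^T)=E_{d-p}(y_g)^\perp .
\end{equation}

Let $Q$ be the closed set of non-negative polynomials that belong to
$E_{d-3}(y)^\perp$ for some $y$. Let $a_0(f)$ be the mean of $f$, and $a_n(f)$ its
coefficient of $\cos nx$. Define the unit vector $v$ by requiring $\ip fv$ to be a
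positive constant times $2a_0(f)+3a_n(f)$.

\begin{lemma}\label{l.Q}
The number $c_1=\frac12\min\{\ip fv: f\in Q,\ |f|=1\}$ is positive.
\end{lemma}

\begin{proof}
Up to a positive factor, a non-zero element of $Q$ is
\[
f(x)=\big(2-2\cos(x-y)\big)^{n-1}\big(1+b\cos(x-\theta)\big),\qquad0\le b\le1 .
\]
Expanding, $|a_n(f)|\le1$ and
$a_0(f)\ge\binom{2n-2}{n-1}-\binom{2n-2}{n}\ge2$, since $n\ge3$. So
$2a_0(f)+3a_n(f)>0$, and we conclude by compactness.
\end{proof}

Put $P(x)=3-2\cos nx$. For $s\ge0$ define the symmetric matrix $B_s$ by
\[
e(y)^TB_s\,e(x)=P(x)P(y)+\sin nx\sin ny
-\frac1{n-1}\sum_{j=1}^{n-1}\cos j(x-y)+s\big(1-\cos(x-y)\big).
\]

\begin{lemma}\label{l.B}
The kernel of $B_0$ is $\R v$, and $B_s$ is invertible for $s>0$. For all $s\ge0$ we
have $e(0)^TB_se(0)=0$ and
\[
e(y)^TB_s\,e(x)\ge(1-\cos nx)+(1-\cos ny).
\]
\end{lemma}

\begin{proof}
The $2n$ polynomials $P$, $\sin nx$, and $\cos jx,\sin jx$ with $1\le j<n$, form a
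basis of $v^\perp$. The matrix $B_0$ is a sum of non-zero multiples of $ff^T$, one
for each $f$ in this basis. For $s>0$ the same is true of $B_s$, with the basis of
$\R^d$ obtained by adding $\one$. This proves the first assertion.

Put $\omega(x)=1-\cos nx$. Then $P=1+2\omega$ and $\sin^2nx\le2\omega(x)$. Hence
\[
P(x)P(y)\ge1+2\omega(x)+2\omega(y),\qquad|\sin nx\sin ny|\le\omega(x)+\omega(y),
\]
and the inequality follows. The value at $(0,0)$ is $1-1=0$.
\end{proof}

In particular, no polynomial $B_0e(y)$ has a zero of order $3$ or more. Fix a compact
neighborhood $\KK$ of the set of all $\pm B_0e(y)$ whose elements have the same
property. There is $\delta>0$ such that the orthogonal projection of any $f\in\KK$
to any $E_3(x)$ has norm at least $2\delta$.

Set $c=c_1^2$. Fix $\eta>0$ and an open ball $\OO$ around $B_0$, so small that for
every $B\in\OO$:
\begin{itemize}
\item if $B$ is invertible, it satisfies $(P_1)$;
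\item $Bw$ and $B^Tw$ lie in $\KK$ whenever $w$ is within $\eta$ of some $\pm e(x)$;
\item $w^TBw'>0$ whenever $w,w'$ are within $\eta$ of $e(\pi/n)$.
\end{itemize}

\subsection{A Harnack inequality}

For a representation $\varrho$ near $\iota|H$ we normalize the limit map by
$\ip\one{\xi_\varrho(x)}=1$. Then $\varrho(h)\xi_\varrho(x)$ is a \emph{positive}
multiple of $\xi_\varrho(hx)$. This holds for generators by continuity, and hence
for all $h$.

\begin{lemma}\label{l.har}
There are a closed surface group $H\subset\PSL(2,\R)$ and a neighborhood $\VV$ of
$\iota|H$ such that, for all $\varrho\in\VV$ and $h\in H\setminus\{1\}$:
\begin{enumerate}
\item $|\xi_\varrho(x)-e(x)|\le\eta$ for all $x$;
\item if $|u-v|\le c_1$, then $|\varrho(h)u|\ge\frac{c_1}2\sigma_1(\varrho(h))$, and a
positive multiple of $\varrho(h)u$ is within $\eta$ of some $\pm e(x)$;
\item if $f\in\KK$ and $\ip f{\xi_\varrho(x)}\ge0$ for all $x$, then
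$g=\varrho(h)^Tf$ satisfies
\[
|g|\ge\delta\,\sigma_3(\varrho(h))\qquad\text{and}\qquad\ip gv\ge c_1|g| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\epsilon>0$ be small in terms of $n,c_1,\eta,\delta,\KK$. By residual
finiteness, there is a closed surface group $H$ all of whose non-trivial elements
move $o$ by more than $\log(2/\epsilon)$. Apply the stability statement of
Section~\ref{s.over} with $p=1,3,d-3,d-1$. We find $\VV$ such that
$|\xi_\varrho-e|\le\epsilon$ and, for $p=1,3$ and all $h\ne1$,
\[
\sigma_{p+1}(\varrho(h))\le\epsilon\,\sigma_p(\varrho(h)),
\]
while $U_p(\varrho(h))$ and $U_p(\varrho(h)^T)$ are $\epsilon$-close to the spaces in
\eqref{e.cartan}. This gives (1).

The line $E_{d-1}(y_h)^\perp$ is spanned by a unit vector $q\in Q$, proportional to
$(1-\cos(x-y_h))^n$. For $|u-v|\le c_1$ we have $\ip qu\ge c_1$. So the component of
$u$ along $U_1(\varrho(h)^T)$ has norm at least $c_1/2$. This component is expanded
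by $\sigma_1$ and sent to $U_1(\varrho(h))$, and the rest of $u$ is expanded by at
most $\epsilon\sigma_1$. This gives (2).

In (3), the projection of $f$ to $U_3(\varrho(h))$ has norm at least $\delta$. So the
component of $g$ in $U_3(\varrho(h)^T)$ has norm at least $\delta\sigma_3$, and the
orthogonal component has norm at most $\epsilon\sigma_3|f|$. Thus $g/|g|$ is within
$O(\epsilon)$ of $E_{d-3}(y_h)^\perp$. Moreover
\[
\ip g{\xi_\varrho(x)}=\ip f{\varrho(h)\xi_\varrho(x)}\ge0\qquad\text{for all }x,
\]
so the polynomial $g/|g|$ is everywhere at least $-\epsilon$. By compactness, if
$\epsilon$ is small enough, any unit vector with these two properties is within $c_1$
of a unit vector of $Q$. Hence $\ip gv\ge c_1|g|$.
\end{proof}

\subsection{Control of the passages near a tangency}

Let $H_1,H_2$ be two copies of $H$.

\begin{prop}\label{p.pos}
Let $\rho_1,\rho_2\in\VV$, and let $B\in\OO$ be invertible. If $F\ge0$ on
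$\partial H_2\times\partial H_1$, then $(P_1)$--$(P_3)$ hold.
\end{prop}

\begin{proof}
Condition $(P_1)$ holds by the choice of $\OO$. Fix $h,k$, put $M=M(k,h)$, and let
$u,u'$ be vectors within $c_1$ of $v$.

For each $y$, the polynomial $B^T\xi_2(y)$ lies in $\KK$ and is non-negative on the
curve $\xi_1$. Lemma~\ref{l.har}(3), applied to $\rho_1$, gives
\[
\xi_2(y)^TB\rho_1(h)u\ge0\qquad\text{for all }y .
\]
So $f=B\rho_1(h)u$ is non-negative on the curve $\xi_2$. By Lemma~\ref{l.har}(2), a
positive multiple of $f$ lies in $\KK$. Applying Lemma~\ref{l.har}(3) again, now to
$\rho_2$, we get $(u')^TMu\ge0$. Therefore, for $|w|,|w'|\le c_1$,
\[
0\le(v+w')^TM(v+w)+(v-w')^TM(v-w)=2\,v^TMv+2\,(w')^TMw .
\]
The best choice of $w,w'$ gives $v^TMv\ge c_1^2\|M\|$, which is $(P_2)$.

For $u=v$, the norm estimates in Lemma~\ref{l.har} give
\[
\|M\|\ge|\rho_2(k)^Tf|\ge C^{-1}\sigma_3(\rho_2(k))\,\sigma_1(\rho_1(h)).
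\]
By symmetry, the same holds with $\sigma_1$ and $\sigma_3$ exchanged. In $\SL(d,\R)$
we have $1\le\sigma_1^2\sigma_3^{d-2}$, so $\sigma_1\sigma_3\ge\sigma_1^{3/5}$ for
$d\ge7$. Multiplying the two estimates,
\[
\|M\|^2\ge C^{-2}\big(\sigma_1(\rho_2(k))\,\sigma_1(\rho_1(h))\big)^{3/5}.
\]
Anosov representations are quasi-isometric embeddings, so this gives $(P_3)$.
\end{proof}

\section{Proof of Theorem~\ref{t.A}}

Choose $s>0$ with $B_s\in\OO$. Let $\WW$ be a small connected open neighborhood of
$(\iota|H,\iota|H,B_s)$ in $\VV\times\VV\times\OO$, on which $B$ is invertible. For
fixed $B$ the map $\Phi$ is a local diffeomorphism. So $\Phi$ is a submersion and
$\UU=\Phi(\WW)$ is open. We may assume that $\UU$ lies in one chart. Define
\[
\tau(\rho_1,\rho_2,B)=\min_{\partial H_2\times\partial H_1}F .
\]
This makes sense for all matrices $B$. The function $\tau$ is locally Lipschitz, and
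concave in $B$. By our normalization of the limit maps, adding $t\one\one^T$ to $B$
adds the constant $t$ to $F$. Hence $\Sigma=\{\tau=0\}\cap\WW$ is a locally Lipschitz
graph in the direction $\one\one^T$. It is non-empty by Lemma~\ref{l.B}.

\begin{prop}\label{p.bd}
In $\WW$ we have $\Phi^{-1}(\An)=\{\tau>0\}$ and $\Phi^{-1}(\partial\An)=\Sigma$. Every
$\rho\in\BB=\Phi(\Sigma)$ satisfies (a), (b) and (c).
\end{prop}

\begin{proof}
If $\tau>0$, then $\rho$ is Anosov by Propositions~\ref{p.pos} and~\ref{p.pp}. If
$\tau\le0$, then $F$ has a zero, because $F(\pi/n,\pi/n)>0$ and the torus is
connected. So $\rho$ is not Anosov. Since $\Phi$ is continuous and open,
$\Phi^{-1}(\partial\An)=\partial\{\tau>0\}=\Sigma$.

On $\Sigma$ we have $F\ge0$, so the same two propositions give (a) and (b). At a zero
$(y,x)$ of $F$, the $C^1$ curve $\xi_1(\partial H_1)$ touches the hyperplane
$(B^T\xi_2(y))^\perp$ from one side. This gives (c).
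\end{proof}

In particular $\Phi(\{\tau<0\})=\UU\setminus\overline\An$, and this set accumulates on
every point of $\BB$. It remains to discard the parameters at which the tangency is
periodic or is not unique. Consider the following closed sets of triples
$(\rho_1,\rho_2,B)$:
\begin{itemize}
\item $Z_x$, for $x\in\partial H_1$: the minimum of $F$ is attained at some $(y,x)$;
\item $Z^y$, for $y\in\partial H_2$: the minimum of $F$ is attained at some $(y,x)$;
\item $Y_j$, for $j\ge1$: it is attained at two points at distance at least $1/j$.
\end{itemize}

\begin{prop}\label{p.null}
Each of these sets has zero Lebesgue measure.
\end{prop}

\begin{proof}
By Fubini's theorem we may fix $\rho_1,\rho_2$ and vary $B$. Let $w\ne0$ be tangent at
$\xi_1(x)$ to the limit curve, which lies in the affine hyperplane
$\ip\one\cdot=1$. Choose $\phi$ with $\ip\phi{\xi_1(x)}=0$ and $\ip\phi w=1$.

Along a line $B+t\,\one\phi^T$, the function $F(\cdot,x)$ does not depend on $t$. Let
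$y$ be a point where it is minimal. If the matrix with parameter $t$ belongs to $Z_x$,
then $(y,x)$ is a global minimum point of the corresponding $F$. So the derivative
along the curve vanishes:
\[
\xi_2(y)^TBw+t=0 .
\]
Thus each such line meets $Z_x$ at most once, and $Z_x$ is null. The case of $Z^y$ is
symmetric.

Every minimum point $(y,x)$ gives a supergradient $\xi_2(y)\xi_1(x)^T$ of the concave
function $B\mapsto\tau$, and distinct points give distinct supergradients. So this
function is not differentiable on $Y_j$, which is therefore null.
\end{proof}

Let $Z$ be the union of the countably many sets $Z_{h^+}$, $Z^{k^+}$ and $Y_j$, and put
$\NN=\Phi(\Sigma\cap Z)$. This set is $\sigma$-compact. Each of the sets forming $Z$
is closed, null, and invariant under translation by multiples of $\one\one^T$. So it
meets the graph $\Sigma$ in a relatively closed, nowhere dense set of zero
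codimension one Hausdorff measure.

On $\Sigma$ the minimum points of $F$ are its zeros, and these depend only on $\rho$.
So each of these intersections is a union of fibers of $\Phi$. As
$\Phi\colon\Sigma\to\BB$ is continuous and open, $\NN$ is meagre in $\BB$. Locally
$\Phi$ is a projection $\R^m\times\R^l\to\R^m$, and $\NN\times\R^l$ has zero
$(m+l-1)$-dimensional measure. By the coarea inequality \cite[2.10.25]{Fe}, $\NN$ has
zero $(m-1)$-dimensional measure.

A non-trivial element of $\Gamma$ that fixes a point of $\partial H_i$ belongs to
$H_i$. Hence (d) holds on $\BB\setminus\NN$, and (e) follows from
Proposition~\ref{p.pp}(4). This proves Theorem~\ref{t.A}. \qed

\begin{proof}[Proof of Corollary~\ref{c.arcs}]
The arcs $\rho_t\in\UU$, $t\in[0,1]$, with $\rho_0\in\An$ and
$\rho_1\notin\overline\An$ form a non-empty open set. The first non-Anosov point of
such an arc lies in $\BB$. Let $N\subset\NN$ be compact. Avoiding $N$ is an open
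condition on the arc. In the chart, the translations that make a given arc meet $N$
form a Lipschitz image of $N\times[0,1]$, which has zero $m$-dimensional measure. So
the condition is also dense. Hence a generic arc avoids $\NN$, and
Theorem~\ref{t.A} applies.
\end{proof}

\end{document}
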